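\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\gnd{G(n,d)}
\newcommand\Gnd{\mathcal G(n,d)}
\newcommand\E{\mathrm E}
\newcommand\pr{\mathrm P}
\newcommand\KL{\mathrm{KL}}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal A}
\newcommand\cH{\mathcal H}
\newcommand\cS{\mathcal S}
\newcommand\whp{w.h.p.}

\begin{document}

\title{\bf The colorability threshold of random regular graphs\\ for every number of colors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For every $k\geq3$ we give a closed formula for a number $\Delta_k$ such that the random $d$-regular graph on $n$ vertices is $k$-colorable \whp\ if $d<\Delta_k$ and non-$k$-colorable \whp\ if $d>\Delta_k+1$.
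A threshold result of this precision was known only for $k$ beyond an unspecified constant.
We also show that the threshold is $(2k-1)\ln k-1+O(\ln k/k)$, even when $d$ and $k$ grow like a small power of $n$.

\medskip\noindent
\emph{Key words:} random regular graphs, graph coloring, hypercontractivity.
\end{abstract}

\section{Introduction}

We write $\gnd$ for a uniformly random simple $d$-regular graph on $n$ vertices, where $d\geq3$ and $dn$ is even.
An event occurs {\bf\em with high probability} (`\whp') if its probability tends to one as $n\to\infty$.

\subsection{Results}

For which degrees $d$ is $\gnd$ $k$-colorable?
The best explicit bound valid for all $k\geq3$ is due to Kemkes, P\'erez-Gim\'enez and Wormald~\cite{KPGW}, who proved $k$-colorability \whp\ for $d<2(k-1)\ln(k-1)$.
The first moment method rules out $k$-colorings for $d\geq(2k-1)\ln k$, so about $\ln k+2$ degrees lie between the two bounds.
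Coja-Oghlan, Efthymiou and Hetterich~\cite{CEH} found a sequence $\eps_k\to0$ such that, for fixed $d$ and $k$, \whp
\begin{equation}\label{eqCEH}
\chi(\gnd)\leq k\ \mbox{ if }d\leq(2k-1)\ln k-2\ln2-\eps_k,\qquad
\chi(\gnd)>k\ \mbox{ if }d\geq(2k-1)\ln k-1+\eps_k.
\end{equation}
Once $k$ exceeds a certain constant, this leaves at most one degree undecided.
But $\eps_k$ is not explicit, so (\ref{eqCEH}) says nothing about any particular $k$.

Our first result removes the assumption that $k$ is large. Let
\[
\Delta_k=2\ln(k-1)\Big/\ln\frac{(k-1)^2}{k^2-3k+3}.
\]

\begin{theorem}\label{Thm_all}
Let $k\geq3$ and $d\geq3$ be fixed.
\begin{enumerate}
\item If $d<\Delta_k$, then $\chi(\gnd)\leq k$ \whp
\item If $d>\Delta_k+1$, then $\chi(\gnd)>k$ \whp
\end{enumerate}
\end{theorem}

For large $k$ we have $\Delta_k=(2k-1)\ln k-2+O(\ln k/k)$.
Our second result locates the threshold within the interval $(\Delta_k,\Delta_k+1)$.
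It closes the gap of $2\ln2-1$ in (\ref{eqCEH}) and allows the degree to grow with $n$.

\begin{theorem}\label{Thm_large}
There are constants $C,c>0$ such that the following holds for all $k=k(n)\geq3$ and $3\leq d=d(n)\leq n^c$.
\begin{enumerate}
\item If $d\leq(2k-1)\ln k-1-C\ln k/k$, then $\chi(\gnd)\leq k$ \whp
\item If $d\geq(2k-1)\ln k-1+C\ln k/k$, then $\chi(\gnd)>k$ \whp
\end{enumerate}
\end{theorem}

The number $\Delta_k$ is never an integer, because $k^2-3k+3>1$ is coprime to $k-1$.
Since $\gnd$ contains an odd cycle \whp, Theorem~\ref{Thm_all} yields

\begin{corollary}\label{Cor_all}
If $d\geq3$ is fixed and is not one of the numbers $\lceil\Delta_k\rceil=5,9,14,19,24,30,36,43,\ldots$, then \whp
\[\chi(\gnd)=\min\{k\geq3:d<\Delta_k\}.\]
\end{corollary}

For instance, \whp\ the chromatic number is $4$ for $d=7,8$, it is $5$ for $d=12,13$, it is $6$ for $d=17,18$, and it is $7$ for $d=22,23$.
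To our knowledge, none of these values was known.
Table~\ref{Tab} gives more.

\begin{table}[ht]
\centering\small
\begin{tabular}{l|ccccccccc}
$k$&3&4&5&6&7&8&9&10&11\\\hline
$k$-colorable up to~\cite{KPGW}&--&6&11&16&21&27&33&39&46\\
$\Delta_k$&4.82&8.74&13.35&18.46&23.96&29.79&35.90&42.26&48.83\\
not $k$-colorable from~\cite{ACG}&6&10&15&20&25&31&37&44&50\\[2mm]
$k$&12&13&14&15&16&17&18&19&20\\\hline
$k$-colorable up to~\cite{KPGW}&52&59&66&73&81&88&96&104&111\\
$\Delta_k$&55.60&62.54&69.65&76.91&84.31&91.84&99.49&107.26&115.14\\
not $k$-colorable from~\cite{ACG}&57&64&71&78&86&93&101&109&117
\end{tabular}
\caption{The numbers $\Delta_k$, and the earlier bounds on $d$ as listed in \cite[Table~1]{ACG}.}\label{Tab}
\end{table}

Theorem~\ref{Thm_large} gives concentration on one explicit value for almost all degrees up to $n^c$.

\begin{corollary}\label{Cor_large}
There is a set $\mathcal X$ of integers with $|\mathcal X\cap[1,x]|=O(x^{2/3})$ such that for all $3\leq d=d(n)\leq n^c$ outside $\mathcal X$, \whp
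\[\chi(\gnd)=\min\{k\geq3:d\leq(2k-1)\ln k-1\}.\]
\end{corollary}

Indeed, let $\mathcal X$ consist of the integers within $C\ln k/k$ of $(2k-1)\ln k-1$ for some $k\geq3$.
Van der Corput's second derivative test gives $\sum_{K<k\leq2K}\exp(2\pi ih(2k-1)\ln k)=O(\sqrt{hK})$ for $h\geq1$.
Hence, by the Erd\H os--Tur\'an inequality with $K^{1/3}$ frequencies, only $O(K^{2/3})$ values $k\in(K,2K]$ contribute to $\mathcal X$ (see~\cite{KN} for both tools).

These results stop short of the full prediction of Zdeborov\'a and Krzakala~\cite{ZK}, which specifies $\chi(\gnd)$ for every $d$.
Theorem~\ref{Thm_all} leaves the single degree $\lceil\Delta_k\rceil$ open for each $k$.
Theorem~\ref{Thm_large} decides this degree for all but $O(K^{2/3})$ of the values $k\leq K$, but not for small $k$.
We have not computed $C$ or $c$.

\subsection{Coloring random regular graphs: techniques and outline}

Both upper bounds on $\chi(\gnd)$ come from the second moment method, which leads to an optimization problem over the joint statistics of two colorings.
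Achlioptas and Naor~\cite{AN} treated the corresponding problem for the Erd\H os--R\'enyi graph by considering the rows of the overlap matrix separately, at a cost of about $\ln k$ in the degree.
Coja-Oghlan and Vilenchik~\cite{CV} recovered this loss for large $k$.
The papers \cite{AM,CEH,KPGW} bound the exponent for $\gnd$ by the Erd\H os--R\'enyi exponent and then import these results.

Our main observation is that on $\gnd$ it costs nothing to treat the rows separately, provided that we work with the exact exponent.
After dualizing, each row is controlled by the sharp hypercontractive inequality on $k$ points, and $\Delta_k$ is the critical exponent in that inequality.
Operator norms were used for moment calculations on random bipartite regular graphs by Galanis, \v Stefankovi\v c and Vigoda~\cite{GSV}.

For Theorem~\ref{Thm_large} we give each coloring the weight $\prod_v1/(1+J_v)$, where $J_v$ is the number of other colors that $v$ could take.
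Dani, Moore and Olson~\cite{DMO} introduced this weight for a first moment bound on permuted colorings.
We show that it also supports a second moment argument, because it gives a cluster of similar colorings a total weight close to one on the exponential scale.
Favoring solutions with few unconstrained variables is an idea that appears in \cite{CP,DKKKPW}.
To reach probability $1-o(1)$ for fixed $k$ we use small subgraph conditioning, as in~\cite{KPGW}.
When $k\to\infty$ it suffices to condition on the graph being simple.

Section~\ref{Sec_pre} contains preliminaries.
Section~\ref{Sec_outline} reduces the upper bounds to three propositions, which are proved in Sections~\ref{Sec_plain}--\ref{Sec_whp}.
The lower bounds follow in Section~\ref{Sec_lower}.
The one in Theorem~\ref{Thm_all} is an evaluation of the interpolation bound of Ayre, Coja-Oghlan and Greenhill~\cite{ACG}.

\subsection{Further related work}

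The first bound in (\ref{eqCEH}) corresponds to the condensation phase transition, which was established for Erd\H os--R\'enyi graphs and large $k$ in~\cite{BCHRV}.
Recently, Chen, Wang and Zhang~\cite{CWZ} showed for every $k\geq3$ that $\gnd$ is $k$-colorable \whp\ below the replica symmetry breaking threshold.
That threshold is characterized by an infinite-dimensional variational problem and equals $(2k-1)\ln k-2\ln2+o(1)$ for large $k$, so Theorem~\ref{Thm_large} goes past it.
Thresholds beyond condensation are known for regular NAE-SAT~\cite{DSS1} and for independent sets in $\gnd$~\cite{CH,DSS2}.

Among small degrees, Shi and Wormald~\cite{SW1,SW2} settled $d=4$ and $d=6$, and \cite{DKKKPW} contains a conditional result for $d=5$.
For growing degrees, $\chi(\gnd)$ was determined up to a factor $1+o(1)$ in \cite{CFRR,FL,KSVW}.
Ben-Shimon and Krivelevich~\cite{BK} proved concentration on two unspecified values for $d=o(n^{1/5})$.

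\section{Preliminaries}\label{Sec_pre}

\subsection{Basics}

Throughout, $m=k-1$ and $\theta=1/m$.
The symbols $O_k(\cdot)$ and $o_k(\cdot)$ refer to $k\to\infty$ and are uniform in all other parameters, while $o(\cdot)$ and $\sim$ refer to $n\to\infty$.
In $k^{O(1)}$ the exponent is an absolute constant.
We choose $c$ so small that each of the finitely many such factors below is at most $n^{0.001}$.

We write $H$ for the entropy, $\KL(\mu,\nu)=\sum_x\mu(x)\ln(\mu(x)/\nu(x))$ and $\chi^2(\mu,\nu)=\sum_x(\mu(x)-\nu(x))^2/\nu(x)$.
Besides Pinsker's inequality $\KL(\mu,\nu)\geq\frac12\|\mu-\nu\|_1^2$, we use the variational inequality
\begin{equation}\label{eqDV}
\E_\mu[h]\leq\KL(\mu,\nu)+\ln\E_\nu[e^h].
\end{equation}
Applying it to $\mu$, $\mu'$ and $h=\ln(\mu'/\nu)$ gives
\begin{equation}\label{eqTriangle}
\KL(\mu,\nu)\leq2\KL(\mu,\mu')+\chi^2(\mu',\nu).
\end{equation}
Let $\varphi(x)=x\ln x-x+1\geq0$, so that $\KL(\mu,\nu)=\E_\nu[\varphi(\mu/\nu)]$.
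As $\varphi(x)/(x-1)^2$ is decreasing, for $B>1$ we have
\begin{equation}\label{eqChi}
\chi^2(\mu,\nu)\leq\frac{(B-1)^2}{\varphi(B)}\KL(\mu,\nu)\qquad\mbox{if }\mu\leq B\nu.
\end{equation}
For large $B$ the coefficient is asymptotic to $B/\ln B$.

For $f:[k]\to\mathbf R$ let $T_\varrho f=\E f+\varrho(f-\E f)$.
Here and in the next statement, expectations and norms refer to the uniform probability measure.
The following is Wolff's extension of the two-point inequality of Lata\l a and Oleszkiewicz; see also \cite[Theorem~10.18]{OD}.

\begin{theorem}[\cite{Wolff}]\label{Thm_hyper}
Let $k\geq3$, let $q>2$ be real and put $u=\ln(k-1)$.
If $\varrho>0$ and $\varrho^2=\sinh(u/q)/\sinh(u-u/q)$, then $\|T_\varrho f\|_2\leq\|f\|_{q/(q-1)}$ for all $f:[k]\to\mathbf R$.
\end{theorem}

We also need a local limit theorem in slowly growing dimension.

\begin{lemma}\label{Lemma_LLT}
There is $c_0>0$ with the following property.
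Let $2\leq B\leq n^{c_0}$ and let $X$ be a random vector in $\mathbf Z^q$ with $q\leq B$ and $\|X\|_\infty\leq B$.
Assume that the law of $X$ is pointwise at least $1/2$ times the law of $Y+U$, where $U$ is uniform on $\{0,e_1,\ldots,e_q\}$ and $Y$ is independent of $U$.
If $z\in\mathbf Z^q$ and $\|z-n\E X\|_2\leq n^{0.6}$, then the probability that $n$ independent copies of $X$ sum to $z$ is $1+O(n^{-0.1})$ times the density at $z$ of the Gaussian with the mean and covariance of that sum.
\end{lemma}
\begin{proof}
The eigenvalues of the covariance matrix of $X$ lie between $B^{-O(1)}$ and $B^{O(1)}$.
The third derivatives of the cumulant generating function are $B^{O(1)}$ in a complex ball of radius $B^{-O(1)}$.
Hence an exponential tilt of norm at most $B^{O(1)}n^{-0.4}$ moves the mean to $z/n$.
The tilt produces the Gaussian exponent up to an error $B^{O(1)}n^{-0.2}$, and it changes the determinant of the covariance by a relative amount $B^{O(1)}n^{-0.4}$.

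The tilted law satisfies the assumption with $1/3$ in place of $1/2$.
Its characteristic function therefore has modulus at most $1-B^{-O(1)}\|t\|_2^2$ on $[-\pi,\pi]^q$.
In the Fourier inversion formula, the range $\|t\|_2>n^{-0.4}$ thus contributes at most $\exp(-n^{0.2}B^{-O(1)})$, which is negligible compared with $(nB)^{-O(q)}$.
In the remaining range the integrand is Gaussian up to a relative error $B^{O(1)}n^{-0.2}$.
\end{proof}

\subsection{The configuration model and small subgraph conditioning}

Give each vertex $d$ clones and let $\Gnd$ be the multi-graph arising from a uniformly random perfect matching of the clones.
Given the event $\cS$ that it is simple, $\Gnd$ is distributed as $\gnd$.
Let $\Xi_j$ count its cycles of length $j\geq1$ and put $\lambda_j=(d-1)^j/(2j)$.
McKay~\cite{McKay} proved that
\begin{equation}\label{eqMcKay}
\pr[\cS]\sim\exp(-\lambda_1-\lambda_2)\qquad\mbox{for }d=o(n^{1/3}).
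\end{equation}

\begin{theorem}[\cite{Janson,RW}]\label{Thm_SSC}
Fix $d$, and let $\delta_1=-1$ and $\delta_j>-1$ for $j\geq2$ satisfy $\sum_j\lambda_j\delta_j^2<\infty$.
Let $Z=Z(\Gnd)\geq0$ have positive mean, and assume that
\begin{enumerate}
\item[i.] $\E[Z\prod_{j\leq l}(\Xi_j)_{q_j}]/\E[Z]\to\prod_{j\leq l}(\lambda_j(1+\delta_j))^{q_j}$ for all fixed $q_1,\ldots,q_l\geq0$, where $(\cdot)_q$ is the falling factorial;
\item[ii.] $\E[Z^2]\leq(1+o(1))\E[Z]^2\exp(\sum_j\lambda_j\delta_j^2)$.
\end{enumerate}
Then $\pr[Z>0\mid\Xi_1=0]\to1$.
\end{theorem}

\subsection{Weighted colorings of random regular graphs}\label{Sec_weights}

Under a $k$-coloring $\sigma$, a color is {\bf\em vacant} at $v$ if it occurs neither at $v$ nor at a neighbor of $v$.
Let $J_v$ be the number of vacant colors and let $w(\sigma)=\prod_vW(J_v)$.
We use two weight functions, namely $W\equiv1$ and $W(j)=1/(1+j)$.

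To treat the first and the second moment together, let $r\in\{1,2\}$.
Let $\cA$ be the set of pairs $s=(\ell,x)$ of elements of $[k]^r$ that differ in every coordinate, and put $\bar s=(x,\ell)$.
A {\bf\em star} consists of a center $\ell$ and leaves $x_1,\ldots,x_d$ such that all the {\bf\em states} $s_i=(\ell,x_i)$ belong to $\cA$.
Its weight is the product of $W(J)$ over the $r$ coordinates, where $J$ is the number of colors that the star does not use in that coordinate.
For a distribution $\pi$ on the possible leaves of $\ell$, let $g_\ell(\pi)$ be the logarithm of the expected weight when the leaves are drawn independently from $\pi$.
Let $\omega$ be the expected weight for $r=1$ and uniform $\pi$, and set
\[
\Sigma_0=\ln k+\frac d2\ln(1-1/k),\qquad\Sigma=\Sigma_0+\ln\omega.
\]

An {\bf\em edge law} is a distribution $\xi$ on $\cA$ with $\xi(s)=\xi(\bar s)$.
We denote its marginal on $[k]^r$ by $p$, and the conditional law of $x$ given $\ell$ by $\xi_\ell$.
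The uniform edge law and its marginal are $\bar\xi$ and $\bar p$.
An $r$-tuple of colorings of $\Gnd$ induces a star at each vertex and a state at each clone; its edge law is the empirical distribution of these states. Define
\[
\Phi_r(\xi)=\frac d2H(\xi)-(d-1)H(p)+\sum_\ell p(\ell)g_\ell(\xi_\ell).
\]
Then $\Phi_r(\bar\xi)=r\Sigma$.

\begin{lemma}\label{Lemma_count}
The expected total weight of the $r$-tuples of $k$-colorings of $\Gnd$ with edge law $\xi$ is at most $(dn)^{O(k^4)}\exp(n\Phi_r(\xi))$.
\end{lemma}
\begin{proof}
Assign stars to the vertices so that $N_s=dn\xi(s)$ clones have state $s$.
This assignment is induced by a tuple of colorings if and only if every clone in state $s$ is matched to one in state $\bar s$.
By Stirling's formula, this has probability
\begin{equation}\label{eqMatch}
\frac{\prod_{\{s,\bar s\}}N_s!}{(dn-1)!!}\leq(dn)^{O(k^4)}\exp\Big(-\frac{dn}2H(\xi)\Big).
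\end{equation}
There are at most $\exp(nH(p))$ ways to choose the centers.
Fix them, and draw the leaves at each center $\ell$ independently from $\xi_\ell$.
Every outcome with the counts $N_s$ has probability $\exp(-dn(H(\xi)-H(p)))$, and the expected weight is $\exp(n\sum_\ell p(\ell)g_\ell(\xi_\ell))$.
The total weight of these outcomes is at most the latter quantity divided by the former.
Multiplying the three bounds gives the assertion.
\end{proof}

\begin{lemma}\label{Lemma_uniform}
For $r=1$ and leaves drawn independently from $\pi$, the number $J$ is stochastically smallest if $\pi$ is uniform.
\end{lemma}
\begin{proof}
Fix two colors $a,b$.
Condition on the set of leaves with a color in $\{a,b\}$ and on the colors of all other leaves.
If this set has size $j\geq1$, then one of $a,b$ is vacant with probability $y^j+(1-y)^j$, where $y=\pi(a)/(\pi(a)+\pi(b))$, and otherwise neither is.
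So averaging $\pi(a)$ and $\pi(b)$ can only make $J$ stochastically smaller.
Repeatedly averaging the largest and the smallest entry leads to the uniform distribution in the limit.
\end{proof}

Suppose that $W(j)=1/(1+j)$ and $d=2k\ln k+O_k(\ln k)$.
For uniform $\pi$ we have $\E[J]=m(1-1/m)^d=1/k+O_k(\ln k/k^2)$ and $\E[J(J-1)]\leq\E[J]^2$.
Consequently, up to additive errors $O_k(\ln k/k^2)$,
\begin{equation}\label{eqEstimates}
\ln\omega=-\frac1{2k},\qquad\ln\E[W(J)^2]=-\frac3{4k},\qquad\Sigma=\frac{(2k-1)\ln k-1-d}{2k}.
\end{equation}

\section{Upper-bounding the chromatic number: outline}\label{Sec_outline}

{\em Up to the end of Section~\ref{Sec_whp} we work in one of the following two settings, where $C_0$ is a large constant and $k_0$ is large in terms of $C_0$.
\begin{description}
\item[(P)] $W\equiv1$, and $k\geq3$ and $3\leq d<\Delta_k$ are fixed.
\item[(W)] $W(j)=1/(1+j)$, $k\geq k_0$, $d\leq n^c$, and $(2k-4)\ln k\leq d\leq(2k-1)\ln k-1-C_0\ln k/k$.
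\end{description}}

Call a coloring {\bf\em balanced} if the size of each color class is within $n^{0.52}$ of $n/k$.
Our random variable is
\[Z=\sum_\sigma w(\sigma),\]
where $\sigma$ ranges over the balanced $k$-colorings of $\Gnd$.
We do not need $k$ to divide $n$.
An edge law is {\bf\em $\eta$-balanced} if each one-dimensional marginal of $p$ gives every color a probability within $\eta$ of $1/k$.
The main task is to show that $\bar\xi$ maximizes $\Phi_2$ among such laws.
In Section~\ref{Sec_plain} we prove

\begin{proposition}\label{Prop_plain}
In setting (P), if $\eta\leq k^{-20}$, then every $\eta$-balanced $\xi$ satisfies
\[\Phi_2(\xi)\leq2\Sigma-\frac{\Delta_k-d}{4(\Delta_k-1)}\|\xi-\bar\xi\|_1^2+k^{O(1)}\eta^2.\]
\end{proposition}

The weighted counterpart is the subject of Section~\ref{Sec_weighted}.

\begin{proposition}\label{Prop_weighted}
In setting (W), if $\eta\leq k^{-20}$, then every $\eta$-balanced $\xi$ satisfies
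\[\Phi_2(\xi)\leq2\Sigma-k^{-3}\|\xi-\bar\xi\|_1^2+k^4\eta^2.\]
\end{proposition}

For an edge law $\xi$ with $r=1$ we have $\Phi_2(\xi\otimes\bar\xi)=\Phi_1(\xi)+\Sigma$.
Hence the two propositions imply that for $r=1,2$ and large $n$,
\begin{equation}\label{eqGap}
\Phi_r(\xi)\leq r\Sigma-n^{-0.95}\qquad\mbox{if $\xi$ is $n^{-0.48}$-balanced and }\|\xi-\bar\xi\|_1>n^{-0.45}.
\end{equation}
In Section~\ref{Sec_whp} we deduce from (\ref{eqGap})

\begin{proposition}\label{Prop_whp}
In both settings we have $\pr[Z>0\mid\cS]=1-o(1)$.
\end{proposition}

\begin{proof}[Proof of part 1 of Theorems~\ref{Thm_all} and~\ref{Thm_large} (assuming Propositions~\ref{Prop_plain}--\ref{Prop_whp})]
For Theorem~\ref{Thm_all} this is Proposition~\ref{Prop_whp} in setting (P).
For Theorem~\ref{Thm_large}, choose $d_0$ large in terms of $k_0$, and $C\geq C_0$ large in terms of $d_0$.
Then the hypothesis forces $k>d_0$.
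If $d\leq d_0$, a greedy coloring suffices.
Otherwise let $k'\leq k$ be the least integer $k'\geq k_0$ with $d\leq(2k'-1)\ln k'-1-C_0\ln k'/k'$.
Then $k'>k_0$, and minimality gives $d\geq(2k'-4)\ln k'$.
Thus (W) holds for $k'$, and $\gnd$ is $k'$-colorable \whp
\end{proof}

\section{The second moment for every $k$}\label{Sec_plain}

{\em In this section we work in setting (P) with $r=2$, and we put $q=\Delta_k$.}

\medskip\noindent
By definition, $y=m^{2/q}$ equals $m^2/(m^2-m+1)<m$, so $q>2$. With $u=\ln m$,
\begin{equation}\label{eqCritical}
\frac{\sinh(u/q)}{\sinh(u-u/q)}=\frac{m(y-1)}{m^2-y}=\frac1{m^2}=\theta^2.
\end{equation}
Thus Theorem~\ref{Thm_hyper} applies with $\varrho=\theta$.
By the convexity of $\sinh$, the left-hand side of (\ref{eqCritical}) is at most $1/(q-1)$.
We record for later use that therefore
\begin{equation}\label{eqKS}
(d-1)\theta^2<1.
\end{equation}

\begin{lemma}\label{Lemma_key}
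Let $\xi$ be any edge law and let $p_1$ be the first marginal of $p$. Then
\[\KL(\xi,\bar\xi)\geq\Big(2-\frac2q\Big)\KL(p,\bar p)-\ln\Big[\frac1k\sum_{a=1}^k(kp_1(a))^{2-2/q}\Big].\]
\end{lemma}
\begin{proof}
Define $f:[k]^2\to[0,\infty)$ by $f(a,b)=(k^2p(a,b))^{1-1/q}$.
Applying (\ref{eqDV}) to $h(\ell,x)=\ln(f(\ell)f(x))$ gives
\[\Big(2-\frac2q\Big)\KL(p,\bar p)\leq\KL(\xi,\bar\xi)+\ln\E_{\bar\xi}[f(\ell)f(x)].\]
Replacing a color by a uniformly random different color has transition operator $T_{-\theta}$.
So the last expectation is $\langle f,(T_{-\theta}\otimes T_{-\theta})f\rangle$, with the inner product of $L^2(\bar p)$.

Split each tensor factor into the constants and the functions of mean zero.
On the four resulting orthogonal subspaces, $T_{-\theta}\otimes T_{-\theta}$ has eigenvalues $1,-\theta,-\theta,\theta^2$, while $I\otimes T_{\theta^2}$ has eigenvalues $1,\theta^2,1,\theta^2$.
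Hence, by Theorem~\ref{Thm_hyper},
\[\E_{\bar\xi}[f(\ell)f(x)]\leq\langle f,(I\otimes T_{\theta^2})f\rangle=\frac1k\sum_a\|T_\theta f(a,\cdot)\|_2^2\leq\frac1k\sum_a\|f(a,\cdot)\|_{q/(q-1)}^2.\]
Finally, $\|f(a,\cdot)\|_{q/(q-1)}=(kp_1(a))^{1-1/q}$ by the choice of $f$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_plain}]
The numbers $kp_1(a)$ have average $1$ and lie within $k\eta$ of $1$.
So the logarithm in Lemma~\ref{Lemma_key} is $O(k^2\eta^2)$. Since $W\equiv1$,
\[\Phi_2(\xi)-2\Sigma=(d-1)\KL(p,\bar p)-\frac d2\KL(\xi,\bar\xi)\leq-\frac{q-d}{2(q-1)}\KL(\xi,\bar\xi)+O(dk^2\eta^2).\]
The assertion follows from Pinsker's inequality, as $d\leq k^2$ by (\ref{eqKS}).
\end{proof}

\section{The weighted second moment}\label{Sec_weighted}

{\em In this section we work in setting (W) with $r=2$. We put $\eps=10^{-5}$. Implicit constants do not depend on $C_0$.}

\subsection{Outline}

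Let $\xi$ be $\eta$-balanced, let $p_1,p_2$ be the marginals of $p$, and let $\rho=kp$ be the {\bf\em overlap matrix}.
Let $\xi^0$ be $p\otimes p$ conditioned on $\cA$. Put
\[z=(p\otimes p)(\cA)=1-\|p_1\|_2^2-\|p_2\|_2^2+\|p\|_2^2,\qquad X=\KL(\xi,\xi^0)=2H(p)-H(\xi)+\ln z,\]
\[t=\sum_{a,b}(\rho_{ab}-1/k)^2,\qquad\Psi(\rho)=\sum_{a,b}\rho_{ab}\ln(k\rho_{ab})-\frac{dk}2\ln(1+t/m^2).\]
Since $\|p_i\|_2^2\geq1/k$, we have $z\leq(m^2+t)/k^2$. Therefore
\begin{equation}\label{eqSplit}
\Phi_2(\xi)\leq2\Sigma_0-\frac{\Psi(\rho)}k-\frac d2X+\sum_\ell p(\ell)g_\ell(\xi_\ell).
\end{equation}
By the Cauchy--Schwarz inequality, Lemma~\ref{Lemma_uniform} and (\ref{eqEstimates}),
\begin{equation}\label{eqCrude}
g_\ell(\pi)\leq-\frac3{4k}+O_k(\ln k/k^2)\qquad\mbox{for all }\ell,\pi.
\end{equation}

The function $\Psi$ is the one studied in \cite{AN,CV}.
We need the following quantitative bound, proved in Section~\ref{Sec_matrix}.

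\begin{lemma}\label{Lemma_matrix}
Let $\rho$ be doubly stochastic. If some entry exceeds $\eps$ and some row has all entries below $1-\eps$, then $\Psi(\rho)\geq1/2$.
\end{lemma}

Near $\bar\xi$ the bound (\ref{eqCrude}) is too weak.
Identify the possible leaves of $\ell$ with $[m]^2$ and let $\upsilon$ be the uniform distribution on $[m]$.
In Section~\ref{Sec_cov} we prove

\begin{lemma}\label{Lemma_cov}
For every distribution $\pi$ on $[m]^2$, with marginals $\pi_1,\pi_2$,
\[g_\ell(\pi)\leq2\ln\omega+o_k(1)\big[\KL(\pi,\upsilon\otimes\upsilon)+d\,\KL(\pi_1,\upsilon)+d\,\KL(\pi_2,\upsilon)\big].\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop_weighted} (assuming Lemmas~\ref{Lemma_matrix} and~\ref{Lemma_cov})]
Dividing $\rho$ by $1+k\eta$ and filling up the rows and columns yields a doubly stochastic $\rho'$ with $\|\rho-\rho'\|_1\leq2k^2\eta$.
Thus $\Psi(\rho)=\Psi(\rho')+O_k(k^{-10})$. There are three cases.

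\medskip\noindent{\bf Case 1: all entries of $\rho'$ are at most $\eps$.}
Let $D=\KL(p,\bar p)$.
As $t=\chi^2(p,\bar p)$ and $p\leq2\eps k\bar p$, (\ref{eqChi}) gives $t\ln k\leq3\eps kD$.
Hence $\Psi(\rho)\geq kD-dkt/(2m^2)\geq kD/2$.
Since $z\geq m^2/k^2-2k\eta^2$,
\begin{equation}\label{eqDe}
\sum_\ell p(\ell)\KL(\xi_\ell,\upsilon\otimes\upsilon)\leq\KL(\xi,\bar\xi)=X+2D-\ln(zk^2/m^2)\leq X+2D+O_k(k\eta^2).
\end{equation}
Next, for $\ell=(a,b)$ the first marginal $\xi^0_{\ell,1}$ of $\xi_\ell^0$ gives $a'\neq a$ a probability proportional to $kp_1(a')-\rho_{a'b}\geq1/2$. So
\[\chi^2(\xi^0_{\ell,1},\upsilon)=O_k\Big(k^2\eta^2+\frac1k\sum_{a'}(\rho_{a'b}-1/k)^2\Big).\]
By the chain rule, $\sum_\ell p(\ell)\KL(\xi_{\ell,1},\xi^0_{\ell,1})\leq X$. Thus (\ref{eqTriangle}) yields
\[d\sum_\ell p(\ell)\KL(\xi_{\ell,1},\upsilon)\leq2dX+O_k(dk^2\eta^2+dt/k^2)\leq2dX+O_k(dk^2\eta^2+D).\]
The same holds for the second marginals.
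Combining these bounds with Lemma~\ref{Lemma_cov} and (\ref{eqSplit}), we obtain
$\Phi_2(\xi)\leq2\Sigma-(D+dX)/4+O_k(dk^2\eta^2)$.
The assertion follows from (\ref{eqDe}) and Pinsker's inequality.

\medskip\noindent{\bf Case 2: every row of $\rho'$ has an entry of at least $1-\eps$.}
We show that $\Phi_2(\xi)\leq2\Sigma-k^{-2}$, which suffices.
After permuting the colors of the second coordinate, we may assume that $\beta_a=1-\rho'_{aa}\leq\eps$ for all $a$.
Row $a$ of $\rho'$ has entropy at most $\beta_a\ln(ek/\beta_a)$ and squared norm at most $1-2\beta_a+2\beta_a^2$. Hence
\begin{equation}\label{eqDiag}
2\Sigma_0-\frac{\Psi(\rho')}k\leq\Sigma_0+\frac1k\sum_a\Big[\beta_a\ln\frac{ek}{\beta_a}-\frac dm(\beta_a-\beta_a^2)\Big].
\end{equation}
For $\ell=(a,a)$ we use (\ref{eqCrude}).
For $\ell=(a,b)$ with $a\neq b$, call a leaf $(a',b')$ blocking if $a'=b$ or $b'=a$.
A star without a blocking leaf has a vacant color in both coordinates, and so has weight at most $1/4$. Thus
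\[g_\ell(\xi_\ell)\leq\ln\big(1/4+d\,\xi_\ell(\mbox{blocking})\big)\leq-\ln4+4d\,\xi_\ell(\mbox{blocking}).\]
Let $\mathcal B\subset\cA$ be the set of states with a blocking leaf.
A blocking leaf satisfies $a'\neq b'$, so $\xi^0(\mathcal B)\leq3k^{-2}\sum_a\beta_a^2+O_k(k^{-10})$.
By (\ref{eqDV}) we have $8\xi(\mathcal B)\leq X+e^8\xi^0(\mathcal B)$, whence
\[4d\,\xi(\mathcal B)-\frac d2X\leq\frac{3e^8\ln k}k\sum_a\beta_a^2+O_k(k^{-8}).\]
Insert these estimates and (\ref{eqDiag}) into (\ref{eqSplit}). As $d/m=2\ln k+O_k(\ln k/k)$ and $3e^8+3<10^4$,
\[\Phi_2(\xi)\leq\Sigma_0-\frac3{4k}+O_k\Big(\frac{\ln k}{k^2}\Big)+\frac1k\sum_a\beta_a\Big[\ln\frac e{4k\beta_a}+10^4\beta_a\ln k+O_k\Big(\frac{\ln k}k\Big)\Big].\]
The bracket is negative for $1/\ln k\leq\beta_a\leq\eps$, and it is $-\ln(k\beta_a)+O_k(1)$ for smaller $\beta_a$.
So only terms with $\beta_a=O_k(1/k)$ can be positive.
Since $\beta\ln(e/(4k\beta))\leq1/(4k)$, we conclude that
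\[\Phi_2(\xi)\leq\Sigma_0-\frac1{2k}+O_k(\ln k/k^2)=\Sigma+O_k(\ln k/k^2).\]
By (\ref{eqEstimates}), $\Sigma\geq(C_0/2-O_k(1))\ln k/k^2$. Hence $\Phi_2(\xi)\leq2\Sigma-k^{-2}$ if $C_0$ is large enough.

\medskip\noindent{\bf Case 3: neither of the above.}
Then $\Psi(\rho')\geq1/2$ by Lemma~\ref{Lemma_matrix}.
Thus (\ref{eqEstimates}), (\ref{eqSplit}) and (\ref{eqCrude}) give $\Phi_2(\xi)\leq2\Sigma-1/(4k)+O_k(\ln k/k^2)$.
\end{proof}

\subsection{Proof of Lemma~\ref{Lemma_matrix}}\label{Sec_matrix}

For the row $\rho_a$ let $D_a=\ln k-H(\rho_a)$, $t_a=\|\rho_a\|_2^2-1/k$ and $\beta_a=1-\max_b\rho_{ab}$.
Call the row {\em heavy} if $\beta_a\leq\eps$, {\em light} if all its entries are at most $\eps$, and {\em medium} otherwise.
Let $s$ be the number of heavy rows, so that $s'=k-s\geq1$.
The maxima of the heavy rows lie in $s$ distinct columns, which we also call heavy.

The function $E(t)=\frac{dk}2\ln(1+t/m^2)$ on $[0,m]$ satisfies $E(0)=0$, $E(m)\leq k\ln k$ (because $\Sigma_0\geq0$) and $E''\geq-2k^{-2}\ln k$.
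With $h=k\ln k/m$, this gives $E(t)\leq ht+t(m-t)k^{-2}\ln k$.
Furthermore, $t\leq s+\sum_{a\ \mathrm{not\ heavy}}t_a$ and $m-t\leq s'+2\sum_{a\ \mathrm{heavy}}\beta_a$. Therefore
\begin{equation}\label{eqRows}
\Psi(\rho)\geq\sum_{a\ \mathrm{heavy}}\Big[D_a-ht_a-\frac{2\beta_a\ln k}k\Big]+\sum_{a\ \mathrm{not\ heavy}}\Big[D_a-\Big(h+\frac{\ln k}k\Big)t_a\Big]-\frac{ss'\ln k}{k^2}.
\end{equation}

Consider a heavy row.
Write $\beta_a=x+y$, where $y$ is its mass outside the heavy columns.
We have $D_a-ht_a=h(1-\|\rho_a\|_2^2)-H(\rho_a)$, so its term in (\ref{eqRows}) is at least $(2\beta_a-3\beta_a^2)\ln k-H(\rho_a)$.
Since $H(\rho_a)\leq x\ln(ek/x)+y\ln(es'/y)$, this is at least
\[x\Big(\ln\frac{kx}e-6x\ln k\Big)+y\Big(\ln\frac{k^2y}{es'}-6y\ln k\Big).\]
The first summand is at least $-e^6/k$ if $x\leq1/\ln k$, and is non-negative otherwise.
The second is at least $\frac y2\ln k+y\ln(k^{1.4}y/(es'))\geq\frac y2\ln k-s'k^{-1.4}$.
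So the heavy rows contribute at least
\begin{equation}\label{eqHeavy}
\frac Y2\ln k-\frac{e^6s}k-ss'k^{-1.4},
\end{equation}
where $Y$ is their total mass outside the heavy columns.

Now consider a row that is not heavy, and let $y_a$ be its mass in the heavy columns.
As $\rho$ is doubly stochastic, these masses sum to $Y$.
By (\ref{eqDV}),
\begin{equation}\label{eqL}
D_a+\frac{y_a}2\ln k\geq L,\qquad\mbox{where }L=-\ln\big(s'/k+sk^{-3/2}\big)\geq(1-k^{-1/2})s/k.
\end{equation}
By (\ref{eqChi}), $t_a\ln k\leq(\eps+o_k(1))D_a$ for light rows and $t_a\ln k\leq(1-\eps+o_k(1))D_a$ for medium rows.
Moreover, a medium row has $D_a\geq\varphi(\eps k)/k\geq\frac\eps2\ln k$.
So in (\ref{eqRows}) a light row contributes at least $(1-2\eps)D_a$, and a medium row contributes at least $\frac\eps4D_a+\frac{\eps^2}8\ln k$.

We combine these bounds with (\ref{eqHeavy}) and (\ref{eqL}), noting that $ss'k^{-1.4}=o_k(1)s'L$.
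If there is a medium row, then $\Psi(\rho)\geq\frac{\eps^2}8\ln k-e^6\geq1/2$.
Otherwise $s\geq1$ and
\[\Psi(\rho)\geq(1-3\eps)s'L-e^6s/k.\]
For $s\leq\sqrt k$ this is at least $1-3\eps-o_k(1)$.
If both $s$ and $s'$ exceed $\sqrt k$, then $s'L\geq\sqrt k/3$.
If $s'\leq\sqrt k$, then $L\geq\ln(\sqrt k/2)$.
In each case $\Psi(\rho)\geq1/2$. \qed

\subsection{Proof of Lemma~\ref{Lemma_cov}}\label{Sec_cov}

Let $y=d\,\KL(\pi_1,\upsilon)+d\,\KL(\pi_2,\upsilon)$.
Since $g_\ell(\pi)\leq0$ and $\ln\omega=O_k(1/k)$, we may assume that $y\leq k^{-1/2}$.
Then $\varphi(m\pi_j(a))\leq k^{-1/2}$, so $m\pi_j(a)=1+O_k(k^{-1/4})$ for $j=1,2$ and all $a$.
In particular, $\chi^2(\pi_j,\upsilon)=O_k(y/d)$ by (\ref{eqChi}).

Let $W_1,W_2$ be the weights of the two coordinates of a star with independent leaves drawn from $\pi$.
Lemma~\ref{Lemma_uniform} gives $\E[W_j]\leq\omega$, so it suffices to bound their covariance.
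Each color is vacant with probability $O_k(k^{-2})$, whence $\mathrm{Var}(W_j)=O_k(1/k)$.

Let $W_j=\sum_{S\subset[d]}W_{j,S}$ be the orthogonal (Hoeffding) decomposition with respect to $\pi_j^{\otimes d}$.
Let $\varrho\leq1$ be the maximal correlation of the two coordinates under $\pi$.
Expanding in tensor products of the singular vectors of the conditional expectation operator, we see that $W_{1,S}$ and $W_{2,S'}$ are orthogonal for $S\neq S'$, and that $|\E[W_{1,S}W_{2,S}]|\leq\varrho^{|S|}\|W_{1,S}\|_2\|W_{2,S}\|_2$. Therefore
\begin{equation}\label{eqCov}
\mathrm{Cov}(W_1,W_2)\leq d\,\|W_{1,\{1\}}\|_2\|W_{2,\{1\}}\|_2+O_k(\varrho^2/k).
\end{equation}
The squares of the non-trivial singular values sum to $\chi^2(\pi,\pi_1\otimes\pi_2)$, and $\pi\leq2k\,\pi_1\otimes\pi_2$.
Thus (\ref{eqChi}) gives
\[\varrho^2\leq O_k(k/\ln k)\,\KL(\pi,\pi_1\otimes\pi_2)\leq O_k(k/\ln k)\,\KL(\pi,\upsilon\otimes\upsilon).\]

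To bound the first term of (\ref{eqCov}), fix colors $a,b$ and let $F=W_j(a,x_2,\ldots,x_d)-W_j(b,x_2,\ldots,x_d)$.
Then $|F|\leq1$, and $F=0$ if both $a$ and $b$ occur among $x_2,\ldots,x_d$.
Under $\upsilon^{\otimes(d-1)}$ the function $F$ has mean zero by symmetry, and second moment $O_k(k^{-2})$.
By Cauchy--Schwarz, the square of its mean under $\pi_j^{\otimes(d-1)}$ is at most
\[O_k(k^{-2})\big[(1+\chi^2(\pi_j,\upsilon))^{d-1}-1\big]=O_k(y/k^2).\]
Hence $\|W_{j,\{1\}}\|_2^2=O_k(y/k^2)$, and the first term of (\ref{eqCov}) is $o_k(1)y$. \qed

\section{From the exponent to high probability}\label{Sec_whp}

{\em In this section we prove Proposition~\ref{Prop_whp}. Either setting is allowed, and $r\in\{1,2\}$.}

\subsection{Outline}

Let $\mu$ be the distribution on stars that is proportional to their weight.
By symmetry, each state $s_i$ is uniform on $\cA$ under $\mu$.
Define symmetric operators on $\mathbf R^\cA$ by
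\[(Kf)(s)=\E_\mu[f(s_2)\mid s_1=s],\qquad(Rf)(s)=f(\bar s),\qquad Q=I+(d-1)K,\]
and let $P$ be the orthogonal projection onto the functions of the center $\ell$.
For $r=2$, the operators $K,R,P$ are the tensor squares of those for $r=1$.
All of them preserve the space $\cH$ of vectors with sum zero.
Let $\cH_+=\{u\in\cH:Ru=u\}$.
For $r=1$ let $\theta_1,\theta_2,\ldots$ be the eigenvalues of $RK$ on $\cH$, and put
\[\delta_j=\sum_i\theta_i^j=\mathrm{tr}\,(RK)^j-1.\]
The trace is a sum of positive terms indexed by the proper $k$-colorings of a $j$-cycle.
Thus $\delta_1=-1$ and $\delta_j>-1$ for $j\geq2$.

\begin{lemma}\label{Lemma_spectrum}
We have $(d-1)|\theta_i|^2<1$ for all $i$, and in setting (W) we have $\sum_{j\geq3}\lambda_j\delta_j^2=O_k(\ln^3k/k)$.
Moreover, for $r=1,2$ the eigenvalues of $Q$ lie in $[1/2,d]$, and $\langle u,(2Q^{-1}-I)u\rangle\geq k^{-O(1)}\|u\|_2^2$ for $u\in\cH_+$.
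\end{lemma}
\begin{proof}
Let $r=1$. By symmetry $K=P-\kappa(I-P)$, where $\pr_\mu[x_1=x_2]=\theta-\kappa(1-\theta)$.
In setting (P) we have $\kappa=0$.
In setting (W) we have $\pr_\mu[x_1=x_2]=\theta\omega'/\omega$, where $\omega'$ is the expected weight with $d-1$ uniform leaves.
As $0\leq\omega-\omega'\leq(1-\theta)^{d-1}$, we get $0\leq\kappa=O_k(k^{-3})$.

If $f:[k]\to\mathbf R$ has sum zero, then $RK$ maps $f(\ell)$ to $f(x)$, and it maps $f(x)$ to $-\theta(1+\kappa)f(x)-\kappa f(\ell)$.
This accounts for $2m$ eigenvalues, which are roots of $\zeta^2+\theta(1+\kappa)\zeta+\kappa$.
On the orthogonal complement of these functions in $\cH$ we have $RK=-\kappa R$.
In setting (P) all eigenvalues are thus $0$ or $-\theta$, and (\ref{eqKS}) applies.
In setting (W) we get $|\theta_i|\leq2/k$ and $|\delta_j|\leq3k(2/k)^j$.
This proves the first sentence.

For $r=1,2$, the operator $Q$ equals $d$ on the range of $P$.
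Its other eigenvalues lie in $[1-d\kappa,1+d\kappa^2]$.
So $\langle u,Q^{-1}u\rangle\geq(1-d\kappa^2)\|u\|_2^2-(1-1/d)\|Pu\|_2^2$.
Let $u\in\cH_+$ and $v=Pu$.
On functions of the center, $PR$ acts as $T_{-\theta}^{\otimes r}$, whence $\langle v,Rv\rangle\leq\theta^2\|v\|_2^2$.
Applying Cauchy--Schwarz to $\|v\|_2^2=\langle u,(v+Rv)/2\rangle$ now gives $\|v\|_2^2\leq\frac12(1+\theta^2)\|u\|_2^2$. Therefore
\[\langle u,(2Q^{-1}-I)u\rangle\geq\Big[\frac{1-(d-1)\theta^2}d-2d\kappa^2\Big]\|u\|_2^2\geq k^{-O(1)}\|u\|_2^2.\qedhere\]
\end{proof}

The next two lemmas are proved in Sections~\ref{Sec_Laplace} and~\ref{Sec_cycles}.

\begin{lemma}\label{Lemma_Laplace}
For $r=1,2$ we have $\E[Z^r]\sim e^{rn\Sigma}\det(I-(d-1)RK)^{-1/2}$, with the determinant taken on $\cH$.
\end{lemma}

\begin{lemma}\label{Lemma_cycles}
For $r=1,2$ we have $\E[Z^r\mathbf 1_\cS]\sim\E[Z^r]\exp(-\lambda_2(1+\delta_2)^r)$.
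If $k$ and $d$ are fixed, then $Z$ satisfies condition i.\ of Theorem~\ref{Thm_SSC}.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop_whp} (assuming Lemmas~\ref{Lemma_Laplace} and~\ref{Lemma_cycles})]
For $r=2$ the eigenvalues of $RK$ on $\cH$ are the $\theta_i$, each taken twice, and the products $\theta_i\theta_{i'}$.
So Lemmas~\ref{Lemma_spectrum} and~\ref{Lemma_Laplace} give
\[\frac{\E[Z^2]}{\E[Z]^2}\sim\prod_{i,i'}\big(1-(d-1)\theta_i\theta_{i'}\big)^{-1/2}=\exp\Big[\sum_{j\geq1}\lambda_j\delta_j^2\Big].\]
By passing to subsequences, we may assume that either $k$ and $d$ are fixed or $k\to\infty$.
In the first case Theorem~\ref{Thm_SSC} applies, and $\pr[\cS]$ is bounded away from zero.
In the second case (\ref{eqMcKay}) and Lemma~\ref{Lemma_cycles} yield
\[\frac{\E[Z^2\mid\cS]}{\E[Z\mid\cS]^2}\sim\exp\Big[\sum_{j\geq1}\lambda_j\delta_j^2-\lambda_1-\lambda_2-\lambda_2(1+\delta_2)^2+2\lambda_2(1+\delta_2)\Big]=\exp\Big[\sum_{j\geq3}\lambda_j\delta_j^2\Big].\]
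This tends to $1$ by Lemma~\ref{Lemma_spectrum}, and Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{Lemma_Laplace}}\label{Sec_Laplace}

We sum over the state counts $N=dn\xi$.
Call $N$ {\em central} if $\|\xi-\bar\xi\|_1\leq n^{-0.45}$.
By Lemma~\ref{Lemma_count} and (\ref{eqGap}), the remaining $N$ contribute at most
\begin{equation}\label{eqTail}
\exp(rn\Sigma-n^{0.04})
\end{equation}
to $\E[Z^r]$.

Consider three random count vectors.
Let $\mathbf N$ count the states in $n$ independent stars drawn from $\mu$.
Let $\mathbf U$ count $dn$ independent uniform states, and let $\mathbf U'$ count the states in $dn/2$ independent uniform pairs $\{s,\bar s\}$.
The total weight of all stars is $(km^d\omega)^r$.
The left-hand side of (\ref{eqMatch}) equals $|\cA|^{-dn/2}\pr[\mathbf U'=N]/\pr[\mathbf U=N]$, and $|\cA|=(km)^r$.
Hence the contribution of $N$ is exactly
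\begin{equation}\label{eqExact}
e^{rn\Sigma}\,\pr[\mathbf U'=N]\,\frac{\pr[\mathbf N=N]}{\pr[\mathbf U=N]}.
\end{equation}
It vanishes unless all the row sums $\sum_xN_{(\ell,x)}$ are divisible by $d$.

Let $N$ be central with this property, and put $u=(N-dn\bar\xi)/\sqrt{dn/|\cA|}\in\cH_+$.
We apply Lemma~\ref{Lemma_LLT}, each time omitting one redundant coordinate, first to the counts of the centers and then to the leaf counts at each center $\ell$.
Its assumption is immediate for uniform samples.
It also holds for the leaves under $\mu$ in setting (W): with probability $1-O_k(1/k)$ no color is vacant even if $x_1$ is ignored, and given any such $x_2,\ldots,x_d$ the leaf $x_1$ is uniform.

The centers contribute a factor $(1+o(1))d^{(k^r-1)/2}\exp(\frac12(1-1/d)\|Pu\|_2^2)$ to the last ratio in (\ref{eqExact}).
Given the centers, the covariance matrix of $\mathbf N$ is that of $\mathbf U$ multiplied by the restriction of $Q$ to the kernel of $P$.
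Altogether,
\begin{equation}\label{eqRatio}
\frac{\pr[\mathbf N=N]}{\pr[\mathbf U=N]}\sim d^{k^r-1}(\det Q)^{-1/2}\exp\Big(-\frac12\langle u,(Q^{-1}-I)u\rangle\Big)
\end{equation}
uniformly in $N$.
Likewise, $\pr[\mathbf U'=N]$ is asymptotic to the density at $u$ of the centered Gaussian on $\cH_+$ with covariance $2I$, multiplied by the covolume of the rescaled lattice $\Lambda=\cH_+\cap\mathbf Z^\cA$.

Any two centers have a common possible leaf.
Therefore the row sums map $\Lambda$ onto the integer vectors with sum zero.
So the divisibility condition selects a coset of a sublattice of index $d^{k^r-1}$, which cancels the first factor in (\ref{eqRatio}).
This sublattice contains $d\Lambda$, and thus has a fundamental domain of diameter $k^{O(1)}$.
Near any central $N$ our Gaussian expressions vary by a factor $1+o(1)$ over such a domain.
We may therefore replace the sum by an integral.

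The range of integration contains the ball $\|u\|_2\leq n^{0.01}$, where $N$ is central and the colorings are balanced.
By Lemma~\ref{Lemma_spectrum}, this ball carries a $1-o(1)$ fraction of the integral over $\cH_+$.
Writing $Q_+$ for the compression of $2Q^{-1}-I$ to $\cH_+$, we find that the central $N$ contribute
\[(1+o(1))\,e^{rn\Sigma}(\det Q\cdot\det Q_+)^{-1/2}.\]
This is at least $\exp(rn\Sigma-k^{O(1)})$, so (\ref{eqTail}) is negligible.

Finally, with respect to the eigenspaces of $R$, the operator $(I+R)Q^{-1}-R$ is block triangular with diagonal blocks $Q_+$ and $I$.
Multiplying it by $Q$ gives $I-(d-1)RK$ (compare \cite[Lemma~4.2]{CH}).
Hence $\det Q\cdot\det Q_+=\det(I-(d-1)RK)$. \qed

\subsection{Proof of Lemma~\ref{Lemma_cycles}}\label{Sec_cycles}

Given an assignment of stars to the vertices, let $M_{st}$ count the ordered pairs of distinct clones of a common vertex that have states $s,t$.
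Call the assignment {\em typical} if $N$ is central and
\[\big|M_{st}-nd(d-1)K(s,t)/|\cA|\big|\leq n^{0.7}\qquad\mbox{for all }s,t.\]
For independent $\mu$-stars, the displayed condition fails with probability at most $\exp(-n^{0.35})$, by Hoeffding's inequality.
On the other hand, the central $N$ that contribute have $\pr[\mathbf N=N]\geq\exp(-n^{0.2})$.
Together with (\ref{eqTail}), this shows that typical assignments account for all but an $\exp(-n^{0.03})$ fraction of $\E[Z^r]$.
The remainder is negligible for both assertions.

So fix a typical assignment and condition on its being induced by colorings.
The matching then consists of independent uniform bijections between the clones in state $s$ and those in state $\bar s$.
There are no loops.
If $k$ and $d$ are fixed and $r=1$, the expected number of $j$-cycles is
\[\frac1{2j}\sum_{s_1,\ldots,s_j}\prod_{i=1}^j\frac{M_{\bar s_is_{i+1}}}{N_{s_i}}+o(1)=\lambda_j\,\mathrm{tr}\,(RK)^j+o(1),\qquad\mbox{where }s_{j+1}=s_1.\]
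In a joint factorial moment, vertex-disjoint cycles contribute the product of these expressions, up to $o(1)$.
Intersecting cycles form a graph with more edges than vertices and contribute $O(1/n)$.
This proves condition i.

For the first assertion, list the potential double edges as $B_1,B_2,\ldots$
Each consists of two disjoint pairs of clones that join the same two vertices and have states $(s,\bar s)$ and $(t,\bar t)$.
Put $p_i=1/(N_sN_t)$. Then
\[\sum_ip_i=\frac14\sum_{s,t}\frac{M_{st}M_{\bar s\bar t}}{N_sN_t}=\lambda_2(1+\delta_2)^r+o(1).\]
Let $\Omega_i$ be the set of our matchings that contain none of $B_1,\ldots,B_{i-1}$.
Since $\sum_ip_i\leq k^{O(1)}$, it suffices to show that
\begin{equation}\label{eqSwitch}
\pr[B_i\mid\Omega_i]=(1\pm k^{O(1)}/n)\,p_i.
\end{equation}

Let $F$ be a set of at most three disjoint pairs of clones with matching states, and take a matching in $\Omega_i$ that contains $F$.
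For each pair $\{e,e'\}\in F$ choose an edge $\{f,f'\}$ with the same respective states, and replace the two by $\{e,f'\}$ and $\{f,e'\}$.
No double edge is created if the chosen edges are at distance at least two from $F$ and from each other.
This excludes only $k^{O(1)}$ of the $N_s\geq n/k^4$ choices for each pair.
The original matching and the choices can be recovered from the result.
Hence, given $\Omega_i$, the set $F$ occurs with probability at most $1+k^{O(1)}/n$ times the product of the corresponding factors $1/N_s$.
This gives the upper bound in (\ref{eqSwitch}).

By a union bound, it also shows that given $\Omega_i$, with probability $1-k^{O(1)}/n$ the two vertices of $B_i$ are at distance at least four and lie on no double edge.
In such a matching we can insert $B_i$ and join the former partners of its clones, reversing the above operation.
The result lies in $\Omega_i$, and each result arises at most $N_sN_t$ times.
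This gives the lower bound in (\ref{eqSwitch}). \qed

\section{The lower bound on the chromatic number}\label{Sec_lower}

\subsection{Proof of Theorem~\ref{Thm_all} (part 2)}

We use the following result, where our parameter $y$ is $(1-\alpha)/k$ in the notation of~\cite{ACG}.

\begin{theorem}[{\cite[Theorem~1.1]{ACG}}]\label{Thm_ACG}
Fix $d,k\geq3$. If for some integer $3\leq d'\leq d$ and some $y\in[0,1/k]$ the number
\[\Sigma_{d',k}(y)=\ln\sum_{i=1}^k(-1)^{i-1}\binom ki(1-iy)^{d'}-\frac{d'}2\ln(1-ky^2)\]
is negative, then $\chi(\gnd)>k$ \whp
\end{theorem}

For $k\leq20$ the least such $d'$ is tabulated in~\cite{ACG}, and Table~\ref{Tab} shows that it is the least integer above $\Delta_k+1$.
Thus we may assume that $x=1/m\leq1/20$. Write $\Delta=\Delta_k$ and let $d>\Delta+1$.

The sum in $\Sigma_{d,k}(y)$ is the probability that some color is missed by $d$ independent trials, each of which produces any given color with probability $y$ and no color with probability $1-ky$.
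By symmetry it equals $k(1-y)^d\,\E[1/(1+J)]$, where $J$ is the number of further colors missed, conditioned on color $k$ being missed.
Under this conditioning each other color has probability $\gamma=y/(1-y)$.
Choose $y$ so that $\gamma=x-x^2/2$; then $y\leq1/k$ and
\[\frac{1-ky^2}{(1-y)^2}=1+2\gamma-m\gamma^2=1+x-x^3/4.\]
Since $(1-x+x^2)^\Delta=x^2$, we have $\E[J]=m(1-\gamma)^d\leq x$ and $\E[J(J-1)]\leq\E[J]^2\leq x^2$.
Using $1/(1+J)\leq1-J/2+J(J-1)/6$, we obtain
\[2\Sigma_{d,k}(y)\leq F(d),\qquad\mbox{where }F(d)=2\ln k-d\ln(1+x-x^3/4)-m(1-\gamma)^d+x^2/3.\]
Because $1-\gamma\geq e^{-x}$, we have $F'\leq-x/2+x^2<0$ on $[\Delta,\infty)$.
It remains to show that $F(\Delta+1)<0$.

We have $\Delta=2\ln m/b$ with $b=\ln(1+x)-\ln(1+x^3)$, and $x(1-0.55x)\leq b\leq x$. Hence
\[2\ln m\leq\Delta x\leq(2+1.14x)\ln m.\]
This yields the three estimates
\begin{align*}
2\ln k-(\Delta+1)\ln(1+x)&=\ln(1+x)-\Delta\ln(1+x^3)\leq x-(0.48+1.99\ln m)x^2,\\
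(\Delta+1)\ln\frac{1+x}{1+x-x^3/4}&\leq(\Delta+1)x^3/4\leq(0.02+0.52\ln m)x^2,\\
-m(1-\gamma)^{\Delta+1}&\leq-x\exp(-x-1.14x\ln m)\leq-x+(1+1.14\ln m)x^2.
\end{align*}
Adding them and $x^2/3$, we find $F(\Delta+1)\leq(0.88-0.33\ln m)x^2$.
This is negative since $\ln m>2.99$, and Theorem~\ref{Thm_ACG} applies. \qed

\subsection{Proof of Theorem~\ref{Thm_large} (part 2)}

If $C$ is large, the hypothesis forces $d$ to be large in terms of $k_0$.
Let $k'$ be the largest integer with $d\geq(2k'-1)\ln k'-1+C_0\ln k'/k'$.
Then $k'\geq\max\{k,k_0\}$, so we may replace $k$ by $k'$.
Now $d=2k\ln k+O_k(\ln k)$.
With $W(j)=1/(1+j)$, (\ref{eqEstimates}) gives $\Sigma\leq-k^{-2}$.

As shown in~\cite{DMO}, every $k$-colorable graph satisfies $\sum_\sigma w(\sigma)\geq1$, where the sum is over all $k$-colorings.
To see this, give each pair of a vertex and a color an independent uniform cost in $[0,1]$.
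Then $w(\sigma)$ is the probability that under $\sigma$ no vertex has a vacant color cheaper than its own.
A coloring of minimum total cost always has this property.

For $r=1$, comparing any edge law $\xi$ with $p\otimes p$ conditioned on $\cA$ gives $H(\xi)\leq2H(p)+\ln(1-\|p\|_2^2)$.
By Lemma~\ref{Lemma_uniform}, therefore,
\[\Phi_1(\xi)\leq H(p)+\frac d2\ln(1-\|p\|_2^2)+\ln\omega\leq\Sigma.\]
There are at most $(dn+1)^{k^2}$ possible edge laws.
Markov's inequality, Lemma~\ref{Lemma_count} and (\ref{eqMcKay}) now give
\[\pr[\chi(\gnd)\leq k]\leq\exp\big(-n/k^2+k^{O(1)}\ln n\big)=o(1),\]
which completes the proof. \qed

\end{document}
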